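\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\ex}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\R}{\mathcal{R}}

\title{The Exact Threshold for Point-to-Set Correlations,\\
and Coloring at the Algorithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Achlioptas, Iliopoulos and Sinclair showed that a local search algorithm
converges if its \emph{charges}, which measure point-to-set correlations between
flaws, satisfy an inequality modeled on the Lov\'asz Local Lemma. We replace
their sufficient condition by a necessary and sufficient one. Bounds on the
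charges determine a number $\Lambda$. If $\Lambda<1$, every algorithm obeying
the bounds converges; if $\Lambda\ge1$, some such algorithm runs forever.

We also sharpen their main application. If a graph has maximum degree $\Delta$
and each neighborhood spans at most $\Delta^2/f$ edges, we list-color it in
polynomial time with $(1+o(1))\Delta/\ln\min\{f,\Delta\}$ colors. This matches
the algorithmic barrier for all large $f$. The bound holds for correspondence
coloring, with $\Delta$ replaced by the maximum color-degree. In that generality
even existence is new, and the triangle-free case proves a conjecture of Cambie
and Kang in its strong form.
\end{abstract}

\section{Introduction}

Many existence problems ask for an object that avoids every member of a list of
\emph{flaws}. The Lov\'asz Local Lemma (LLL)~\cite{EL} supplies one when the
flaws are unlikely and weakly dependent, and Moser and Tardos~\cite{MT} showed
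that local search finds it. Achlioptas, Iliopoulos and Sinclair~\cite{AIS}
extended this to algorithms that both resample and backtrack. Their charge
$\gamma_i^S$ measures how strongly an attempt to fix flaw $i$ tends to introduce
the set of flaws $S$. Their main theorem says that the algorithm converges if
there are numbers $\psi_i>0$ with
\begin{equation}\label{eq:AIS}
\zeta:=\max_i\ \frac1{\psi_i}\sum_S\gamma_i^S\prod_{j\in S}\psi_j<1 .
\end{equation}

For the classical LLL the best possible condition is known, by work of
Shearer~\cite{Sh85}. Condition~\eqref{eq:AIS} is not best possible.
Kolmogorov~\cite{K2} showed that it is incomparable with the cluster expansion
condition of~\cite{AIK}, and gave a family of sufficient conditions $(\star)$
containing both. The main contribution of this paper is the exact condition.

\paragraph{A coloring algorithm.}
Let $G$ have maximum degree $\Delta$, and let each neighborhood span at most
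$\Delta^2/f$ edges. The main application in~\cite{AIS} colors $G$ efficiently
with $(4+\epsilon)\Delta/\ln f$ colors, and with
$(2+\epsilon)\Delta/\ln f$ colors when $f$ is nearly $\Delta^2$.

\begin{theorem}[Informal Statement]
For all large $f$ and $\Delta$, such a graph can be list-colored efficiently
from lists of size $(1+\epsilon)\Delta/\ln\min\{f,\Delta\}$. It suffices for the
degree and sparsity assumptions to hold for each color separately.
\end{theorem}

\paragraph{Backtracking algorithms.}
For the single-constraint backtracking algorithm of~\cite{AIS} our threshold has
a closed form. It is Shearer's condition (Section~\ref{sec:back}).

\subsection{An exact algorithmic LLL condition}

Charges bound the probability flow into a state, sorted according to the flaws
present at its source. The worst flow consistent with these bounds is therefore
the solution of a linear program. These programs define an operator $\T$ on
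functions of sets of flaws, and $\Lambda$ is its growth rate.

\begin{theorem}[Informal Statement]
Among all algorithms obeying given bounds on the charges, the worst probability
of running for $t$ steps is $\min\{1,\Lambda\}^t$, up to subexponential factors.
\end{theorem}

Thus no condition that uses only the charges can do better. Like Shearer's
condition, ours has exponential size, and we do not claim that it can be checked
efficiently. Local conditions such as~\eqref{eq:AIS} are certificates for it.

\subsection{Technical overview}

The proof of convergence needs no witness sequences. We bound the density of the
current state by a function of its set of flaws, and $\T$ propagates the bound.
For the converse we take an eigenvector of $\T$ and turn the optimal flows into
a Markov chain. The tools are standard in Perron--Frobenius theory and
risk-sensitive control~\cite{HM}, and the spectral view of local search comes
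from~\cite{AIS}.

The coloring algorithm is a nibble, and each round uses only the classical
Moser--Tardos theorem. As in Johansson's method~\cite{Jo,MR}, every color
carries a weight, which grows at a rate equal to the load on that color and must
stay below a cap. In the presence of $4$-cycles the loads fluctuate, so heavily
loaded colors reach the cap early. We simply discard them. The remaining
lifetime of a color is a convex function of its load, so lightly loaded colors
make up the loss. This use of convexity goes back to Shearer~\cite{Sh83}, and
its weighted form is due to Martinsson and Steiner~\cite{MS}. The new ingredient
is a separate clock at each vertex. It raises the activation rate of the vertex
just enough to color it before its weight runs out, without raising the expected
load on its neighbors.

\subsection{Related work}

Molloy~\cite{Mo} obtained $(1+o(1))\Delta/\ln\Delta$ for triangle-free graphs.
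Davies et al.~\cite{DKPS} extended the algorithm of~\cite{AIS} to other sparsity
conditions, again for $f$ near $\Delta^2$. Hurley and Pirot~\cite{HP} proved
$\chi_\ell\le(1+o(1))\Delta/\ln\min\{f,\Delta\}$ by a counting argument, which
gives no algorithm and uses the maximum degree of $G$.

Less was known in terms of the color-degree $d$. Cambie and Kang~\cite{CK}
proved the bound $(1+o(1))d/\ln d$ for bipartite graphs and conjectured it for
triangle-free graphs. The strong form of their conjecture
\cite[Conjecture~1.13]{ABD2} assumes only that the cover is triangle-free. Alon
and Assadi~\cite{AA} obtained the constant $8$ for lists. Anderson, Bernshteyn
and Dhawan obtained $4+o(1)$ in general~\cite{ABD2}, and $1+o(1)$ for
$K_{s,t}$-free covers~\cite{ABD1}. Locally sparse covers were treated
in~\cite{ADK}, with constants at least $4$; that paper notes that the conjecture
was open even for lists. Two recent results are incomparable with ours: the
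bound $O(\Delta/\ln\Delta)$ for clique-free graphs~\cite{OAI}, and the constant
$1+o(1)$ for ordinary coloring of $K_{t,t,t}$-free graphs~\cite{DTY}. The latter
also uses weights and a Shearer-type potential.

\section{Statement of results}

\subsection{The exact condition}

An \emph{algorithm} consists of a finite set $\Omega$ with a probability measure
$\mu>0$, flaws $f_1,\dots,f_m\subseteq\Omega$, and a distribution
$\rho_i(\sigma,\cdot)$ on $\Omega$ for each $\sigma\in f_i$. Put
$U(\sigma)=\{i:\sigma\in f_i\}$. While $U(\sigma)\neq\emptyset$, the algorithm
\emph{addresses} some $i\in U(\sigma)$ by moving to a state drawn from
$\rho_i(\sigma,\cdot)$. We write $U-i$ and $U+i$ for $U\setminus\{i\}$ and
$U\cup\{i\}$.

A \emph{rule} $\R$ assigns to each nonempty $U\subseteq[m]$ a nonempty set
$\R(U)\subseteq U$. The algorithm \emph{follows} $\R$ if it always addresses a
flaw in $\R(U(\sigma))$; the choice may be random and may depend on the past.
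After relabeling, the $\pi$-strategies of~\cite{AIS} are the rule
$\R(U)=\{\min U\}$.

The \emph{inflow} to a state $\tau$ through flaw $i$ is the vector
\[
y_{i,\tau}(U)=\frac1{\mu(\tau)}\sum_{\sigma:\,U(\sigma)=U}\mu(\sigma)\rho_i(\sigma,\tau)
\qquad(i\in U\subseteq[m]).
\]

\begin{definition}
A \emph{table} is a finite list of triples $(i,c,\gamma)$, where $\gamma\ge0$
and $c$ is a nonnegative function on pairs of subsets of $[m]$. Let $\Y_i(V)$ be
the set of vectors $(y(U))_{U\ni i}\ge0$ satisfying
\[
\sum_U c(U,V)\,y(U)\le\gamma
\]
for all triples with first entry $i$. We require each $\Y_i(V)$ to be bounded.
An algorithm \emph{obeys} the table if $y_{i,\tau}\in\Y_i(U(\tau))$ for all $i$
and $\tau$. The table is \emph{nondegenerate} if $\gamma>0$ in every triple for
which $c(U,U-i)>0$ for some $U\ni i$.
\end{definition}

The hypotheses of~\cite{AIS} form a table. There, a set $P$ of flaws is
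\emph{primary}, meaning that none of them is removed by addressing another flaw.
Write $S\sqsubseteq T$ if $S\subseteq T$ and $S\cap P=T\cap P$. A step from flaw
set $U$ to flaw set $V$ that addresses $i$ \emph{introduces} $V\setminus(U-i)$.
The \emph{standard table} consists of the triples
\[
\bigl(i,\ \mathbf 1[S\sqsubseteq V\setminus(U-i)],\ \gamma_i^S\bigr)
\qquad\text{and}\qquad
\bigl(i,\ \mathbf 1[(U-i)\cap P\not\subseteq V],\ 0\bigr).
\]
Obeying it means exactly that the flaws in $P$ are primary and the charges are
at most $\gamma_i^S$. It is nondegenerate when all $\gamma_i^\emptyset>0$.

Given a table and a rule, define for nonnegative functions $w$ on the nonempty
subsets of $[m]$
\[
(\T w)(V)=\sum_{i=1}^m\ \max_{y\in\Y_i(V)}\sum_{U:\,i\in\R(U)}y(U)\,w(U),
\qquad
\Lambda=\inf_{w>0}\ \max_{V\ne\emptyset}\frac{(\T w)(V)}{w(V)} .
\]

\begin{theorem}[Main Result]\label{thm:main}
Fix a table and a rule $\R$.
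\begin{enumerate}
\item[(a)] Suppose that $w>0$ and $\T w\le\lambda w$. Any algorithm that obeys
the table and follows $\R$, from any initial distribution, is still in a flawed
state after $t$ steps with probability at most
$\lambda^t\,w_{\max}/(\mu_{\min}w_{\min})$.
\item[(b)] If the table is nondegenerate, there is an algorithm on at most
$(m+1)2^m$ states that obeys it, follows $\R$, and for every $t$ is still in a
flawed state after $t$ steps with probability at least $\min\{1,\Lambda\}^t$.
\end{enumerate}
Hence all algorithms that obey a nondegenerate table and follow $\R$ terminate
almost surely if and only if $\Lambda<1$.
\end{theorem}

For $\lambda=1-\delta$, part (a) bounds the failure probability after
$(T_0+s)/\delta$ steps by $2^{-s}$, where
$T_0=\log_2\mu_{\min}^{-1}+\log_2(w_{\max}/w_{\min})$.

For the standard table there is a linear form. Let $A$ be the matrix, indexed by
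the subsets of $[m]$, with
\[
A[R,(R-i)\cup S]=\gamma_i^S
\qquad\text{for } R\neq\emptyset,\ i=\min R,\ S\cap(R-i)=\emptyset,
\]
and all other entries zero. Write $\varrho(A)$ for its spectral radius.

\begin{corollary}\label{cor:matrix}
For the standard table and the rule $\R(U)=\{\min U\}$ we have
$\Lambda\le\varrho(A)\le\zeta$, for every choice of the $\psi_i$
in~\eqref{eq:AIS}. If $P=[m]$, then $\Lambda=\varrho(A)$.
\end{corollary}

\begin{remark}
The weighted charges in Kolmogorov's condition $(\star)$ also form a table,
since their weights depend only on $U(\sigma)$ and $U(\tau)$. If $(\star)$
holds, it still holds after a small increase in these charges, which makes the
table nondegenerate. Then \cite[Theorem~8(a)]{K2} and part (b) give $\Lambda<1$.
So Theorem~\ref{thm:main} subsumes $(\star)$. Section~\ref{sec:back} shows that
the gain over both \eqref{eq:AIS} and $(\star)$ can be an unbounded factor.
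\end{remark}

\begin{remark}
The rule $\R(U)=U$ gives the threshold for arbitrary flaw choice. Take
$P=\emptyset$, with $\gamma_i^S=p$ for $S\subseteq\{i\}$ and $\gamma_i^S=0$
otherwise. Then \eqref{eq:AIS} holds for every $p<1$, whereas
$(\T w)([m])\ge mp\,w([m])$. So some algorithm runs forever already at $p=1/m$.
This confirms the expectation in \cite[Remark~2.3]{AIS}; see also~\cite{K1}.
\end{remark}

\subsection{Graph coloring}

A (correspondence) \emph{cover} is a graph $H$ whose nodes, called
\emph{colors}, are partitioned into independent sets $L(v)$, $v\in V$, called
\emph{lists}, such that each color has at most one neighbor in each list. A
\emph{coloring} is an independent set of $H$ that meets every list. Running
times count real arithmetic at unit cost.

\begin{theorem}\label{thm:color}
For every $\epsilon>0$ there is $f_\epsilon$ such that the following holds
whenever $f_\epsilon\le f\le d$. Let $H$ be a cover of maximum degree at most
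$d$ in which each neighborhood spans at most $d^2/f$ edges. If every list has
size at least
\[
(1+\epsilon)\,d/\ln f,
\]
then $H$ has a coloring, and a randomized algorithm finds one in expected
polynomial time.
\end{theorem}

Taking $f=d$ proves the strong form of the Cambie--Kang conjecture.

\begin{corollary}
For every $\epsilon>0$ and all large $d$, every triangle-free cover of maximum
degree at most $d$ with lists of size at least $(1+\epsilon)d/\ln d$ has a
coloring.
\end{corollary}

A list assignment for a graph $G$ gives a cover, whose colors are the pairs
$(v,c)$ with $c$ in the list of $v$. The pairs $(u,c)$ and $(v,c)$ are adjacent
when $uv\in E(G)$. Each neighborhood in this cover is a subgraph of a
neighborhood in $G$. We obtain the following strengthening of Theorems~2.5
and~2.6 of~\cite{AIS}.

\begin{corollary}\label{cor:graph}
Let $G$ have maximum degree $\Delta$, let each neighborhood span at most
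$\Delta^2/f$ edges, and let $\min\{f,\Delta\}\ge f_\epsilon$. Then $G$ can be
colored in expected polynomial time from any lists of size at least
$(1+\epsilon)\Delta/\ln\min\{f,\Delta\}$.
\end{corollary}

\begin{remark}
The constant $1$ is the algorithmic barrier throughout the range. Take a
triangle-free $k$-regular graph $G_0$ on $n$ vertices, with $k$ large. Replace
its vertices by cliques of size $b$ and its edges by complete bipartite graphs.
Then $\Delta=b(k+1)-1$, and we may take $f=k/2$. A coloring with
$(1-\epsilon)\Delta/\ln f$ colors yields an independent set of size
$(1+\epsilon)n\ln k/k$ in $G_0$. Finding such sets efficiently in random regular
graphs is a long-standing open problem (see~\cite{DKPS}). For existence alone
the best constant lies in $[1/2,1]$~\cite{HP}, and we do not narrow that gap.
\end{remark}

\section{Proof of the main theorem}

\subsection{Bounding the density}

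\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
For a flawed state $\sigma$, let $\nu_t(\sigma)$ be the probability of being at
$\sigma$ after $t$ steps. Put $C=1/(\mu_{\min}w_{\min})$. We claim that
$\nu_t(\sigma)\le C\lambda^t\mu(\sigma)\,w(U(\sigma))$. This is clear for $t=0$.
If it holds for $t$, and $U(\tau)=V\neq\emptyset$, then
\[
\nu_{t+1}(\tau)\le\sum_{\sigma}\sum_{i\in\R(U(\sigma))}\nu_t(\sigma)\rho_i(\sigma,\tau)
\le C\lambda^t\mu(\tau)\sum_i\sum_{U:\,i\in\R(U)}y_{i,\tau}(U)\,w(U).
\]
Since $y_{i,\tau}\in\Y_i(V)$, the last double sum is at most
$(\T w)(V)\le\lambda w(V)$. This proves the claim. Now sum it over the flawed
states.
\end{proof}

\subsection{The extremal algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The operator $\T$ is continuous, as each $\Y_i(V)$ is a polytope. For $\eta>0$,
apply Brouwer's theorem to the map
$w\mapsto(\T w+\eta\mathbf 1)/\|\T w+\eta\mathbf 1\|_1$ on the probability
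simplex. We obtain $w_\eta>0$ with
$\T w_\eta+\eta\mathbf 1=\lambda_\eta w_\eta$, so $\lambda_\eta\ge\Lambda$.
Letting $\eta\to0$ along a subsequence gives a nonzero $w\ge0$ with
$\T w=\lambda w$ and $\lambda\ge\Lambda$. Let $y^*_{i,V}\in\Y_i(V)$ attain the
maxima that define $\T w$.

Define a matrix on the pairs $(U,i)$ with $i\in\R(U)$ by
\[
B[(U,i),(V,j)]=y^*_{i,V}(U).
\]
The nonzero vector $(U,i)\mapsto w(U)$ is a left eigenvector of $B$ with
eigenvalue $\lambda$. Hence $\varrho:=\varrho(B)\ge\Lambda$. By the
Perron--Frobenius theorem there is a probability vector $g$ with
$Bg=\varrho g$.

Our algorithm has two kinds of states. The \emph{core} states are the pairs
$(U,i)$ in the support of $g$; such a state has flaw set $U$ and measure
$g(U,i)$. For each $U\subseteq[m]$ there is also an \emph{exit} state
$\langle U\rangle$, with flaw set $U$ and measure $M^{m+1-|U|}$, where $M$ is
large. Normalizing the measure does not affect inflows.

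Addressing $i$ at $(U,i)$ leads to the core state $(V,j)$ with probability
\[
\frac{B[(U,i),(V,j)]\;g(V,j)}{\max\{1,\varrho\}\;g(U,i)} .
\]
These probabilities sum to $\min\{1,\varrho\}$. In all remaining cases,
addressing a flaw $i$ at a state with flaw set $U$ leads to
$\langle U-i\rangle$.

The inflow to a core state $(V,j)$ through $i$ is coordinatewise at most
$y^*_{i,V}$, so it lies in $\Y_i(V)$. The inflow to $\langle V\rangle$ through
$i$ vanishes if $i\in V$. Otherwise it is supported on $U=V+i$, where it is at
most
\[
(1+M^{m-|V|})/M^{m+1-|V|}\le2/M .
\]
By nondegeneracy it lies in $\Y_i(V)$ once $M$ is large. So the algorithm obeys
the table.

Start in the core, address $i$ at $(U,i)$, and follow $\R$ arbitrarily at exit
states. All core states are flawed, and each step from the core stays there with
probability $\min\{1,\varrho\}\ge\min\{1,\Lambda\}$.
\end{proof}

\subsection{Charges as matrix entries}

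\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
The positive vector $\Psi(R)=\prod_{j\in R}\psi_j$ satisfies
$A\Psi\le\zeta\Psi$, so $\varrho(A)\le\zeta$.

Let $\lambda>\varrho(A)$. The row vector
$a=\mathbf 1^\top\sum_{t\ge0}\lambda^{-t}A^t$ is positive, and $aA\le\lambda a$.
Put $w(U)=\min\{a(R):R\sqsubseteq U\}$. Fix $V\neq\emptyset$, and choose
$R'\sqsubseteq V$ with $w(V)=a(R')$.

Let $y\in\Y_i(V)$, and consider $U$ with $\min U=i$ and $y(U)>0$. Then
$(U-i)\cap P\subseteq V$. Set
\[
I=V\setminus(U-i),\qquad S=R'\cap I,\qquad R=(R'\setminus I)+i .
\]
Since $R'\cap P=V\cap P$, we have $S\sqsubseteq I$ and $R\sqsubseteq U$. In
particular $w(U)\le a(R)$. Also $\min R=i$, and $R'$ is the disjoint union of
$R-i$ and $S$. Thus $R$ determines $i$ and $S$, and the sets $U$ that give the
same $R$ have total $y$-mass at most $\gamma_i^S=A[R,R']$. Therefore
\[
(\T w)(V)\le\sum_R a(R)A[R,R']\le\lambda a(R')=\lambda w(V),
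\]
which proves $\Lambda\le\varrho(A)$.

If $P=[m]$, then $\Y_i(V)$ is a box: $y(U)\le\gamma_i^{V\setminus(U-i)}$ if
$U-i\subseteq V$, and $y(U)=0$ otherwise. So $\T w=wA$ on the nonempty sets. The
row of $A$ indexed by $\emptyset$ is zero, and the Collatz--Wielandt formula
gives $\Lambda=\varrho(A)$.
\end{proof}

\section{Graph coloring proofs}

Write $v(x)$ for the vertex whose list contains the color $x$, and $x\sim y$ for
adjacency in $H$. Two vertices are \emph{adjacent} if an edge of $H$ joins their
lists. By the definition of a cover,
\begin{equation}\label{eq:disjoint}
\text{distinct colors of one list have disjoint closed neighborhoods.}
\end{equation}

Besides the bounds of Chernoff and Hoeffding, we use two results.
\begin{itemize}
\item \emph{Moser--Tardos}~\cite{MT}. Suppose that $N$ events are determined by
independent variables, that each has probability at most $p$ and shares
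variables with at most $k\ge1$ others, and that $\mathrm ep(k+1)\le1$. Then
resampling avoids them all after at most $N$ resamplings in expectation.
\item \emph{Freedman}~\cite{Fr}. Consider a martingale whose increments are at
most $b$ in absolute value. The probability that it falls by at least $t$ while
its conditional variances sum to at most $v$ is at most $\exp(-t^2/(2v+2bt))$.
\end{itemize}

Call an edge of $H$ \emph{clean} if it lies in no triangle. We prove the
following case first, and reduce to it in Section~\ref{sec:reduce}.

\begin{proposition}\label{prop:core}
Fix $\alpha\in(0,1/20]$ and let $d$ be large. Let $H$ be a cover of maximum
degree at most $d$, with lists of size $q=\lceil(1+5\alpha)d/\ln d\rceil$, in
which each color meets at most $d^{1-\alpha}$ edges that are not clean. Then a
coloring can be found in expected time $|V|\,d^{O(1)}$.
\end{proposition}

\subsection{The algorithm}

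Put
\[
\ell=\ln d,\qquad h=d^{-\alpha/20},\qquad \hat p=h^{20}=d^{-\alpha}.
\]
Thus $h\ell^C\to0$ for every fixed $C$.

\subsubsection{The state}

We maintain a partial coloring. Each uncolored vertex $u$ has a \emph{clock}
$s_u\in[h^2,1]$, and each color $x$ has a \emph{weight}
$p_x\in\{0\}\cup[1/q,\hat p]$. A color is \emph{live} if $p_x>0$. A live color
always belongs to an uncolored vertex and has no neighbor among the colors
already used. Initially $s_u=1$ and $p_x=1/q$.

The \emph{rate} of $x$ is $r_x=p_x/s_{v(x)}$ if $x$ is live, and $0$ otherwise.
Let $\kappa_x$ be the total rate of the neighbors joined to $x$ by clean edges,
and $\beta_x$ the total rate of its other neighbors. The \emph{load} of $x$ is
\[
D_x=1+\kappa_x+\ell\beta_x .
\]
On $[1,\infty)$, the function $\varphi(D)=\max\{0,\,1/D-1/\ell^2\}$ is convex,
nonincreasing, $1$-Lipschitz and at most $1/D$. For live $x$ put
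$a_x=\ln(\hat p/p_x)\in[0,\ell]$. Define
\[
p(u)=\sum_{x\in L(u)}p_x,\qquad
\Phi_u=\sum_{x\in L(u)\text{ live}}p_x\,a_x\,\varphi(D_x),\qquad
Q(s)=s+h\ln(s/h^2).
\]
Informally, $\Phi_u$ is the supply of weight left to $u$, and $Q(s_u)$ is the
amount that $u$ still needs.

We run at most $\ell^2/h$ rounds. After $j$ rounds, the following will hold for
every live $x$ and every uncolored $u$:
\begin{enumerate}
\item[(I1)] $D_x\le\ell^2$;
\item[(I2)] $p(u)\le1+jh^2$;
\item[(I3)] $\Phi_u\ge\alpha/4$, and if $s_u>h^2$ then
$(1-\alpha)\Phi_u\ge Q(s_u)+\alpha-jh^2$.
\end{enumerate}
Since $jh^2=o(1)$ and $\Phi_u\le\ell\,p(u)$, these imply
\begin{equation}\label{eq:basic}
\frac{\alpha}{4\ell}\le p(u)\le2,\qquad p_x\le r_x\le h^{18},\qquad
h\sum_{y\sim x}r_y\le h\ell^2=o(1).
\end{equation}

Initially $D_x\le1+(d+\ell d^{1-\alpha})/q\le(1+o(1))\ell/(1+5\alpha)$ and
$a_x=(1-\alpha-o(1))\ell$. Hence
\[
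(1-\alpha)\Phi_u\ge(1-\alpha)^2(1+5\alpha)-o(1)\ge1+2\alpha-o(1).
\]
As $Q(1)=1+o(1)$, the invariants hold for $j=0$.

\subsubsection{The actions}

For each uncolored $u$, put
\[
\xi_u=(1-\alpha)\,h\,p(u)/s_u,\qquad s'_u=\max\{s_u\mathrm e^{-\xi_u},\,h^2\}.
\]
These numbers are fixed before any random choice is made. A round consists of
the following steps.
\begin{enumerate}
\item \emph{Activate} each live $x$ independently with probability
$1-\mathrm e^{-hr_x}$, and let $X_x$ be the indicator of this. A color is
\emph{hit} if it has an activated neighbor.
\item Color each vertex that has an activated color which is not hit, using one
such color.
\item Put $\tilde p_x=p_x\mathrm e^{h\kappa_x}\mathbf 1[x\text{ is not hit}]$.
Put $\tilde r_x=\tilde p_x/s'_{v(x)}$ if $v(x)$ is still uncolored, and
$\tilde r_x=0$ otherwise. Let $\tilde D_x$ be the load computed from the rates
$\tilde r$.
\item The new clocks are $s'_u$. The new weight $p'_x$ is $0$ if $v(x)$ is
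colored, if $\tilde p_x>\hat p$, or if $\tilde D_x>\ell^2$. Otherwise it is
$\tilde p_x$.
\end{enumerate}
The coloring stays proper. Indeed, the new colors were live and are not hit, and
all their neighbors receive weight $0$.

\subsubsection{The flaws}

For each $u$ that is uncolored at the start of the round, whether or not it gets
colored, put
\[
Z_u=\sum_{x\in L(u)\text{ live}}\tilde p_x\,\tilde a_x\,\varphi(\tilde D_x),
\qquad\text{where }\tilde a_x=\max\{0,\,a_x-h\kappa_x\}.
\]
We associate three flaws with $u$:
\begin{enumerate}
\item[(F1)] $\sum_{x\in L(u)}\tilde p_x>p(u)+h^2$;
\item[(F2)] $Z_u<\Phi_u-h\,p(u)-h^2$;
\item[(F3)] $s_u=h^2$ and $u$ stays uncolored.
\end{enumerate}
In each round we resample the variables $X_x$ until no flaw is present, and only
then commit to the outcome.

\subsection{Proving termination}

\begin{lemma}\label{lem:flaws}
If (I1)--(I3) hold, then each flaw has probability at most $\exp(-h^{-1/2})$.
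\end{lemma}

We first derive the proposition from this lemma.

\begin{proof}[Proof of Proposition~\ref{prop:core}]
The flaws of $u$ depend only on the lists within distance two of $u$, and each
vertex is adjacent to at most $qd\le d^2$ others. So each flaw shares variables
with $d^{O(1)}$ others. By Lemma~\ref{lem:flaws} and the Moser--Tardos theorem,
we find a flawless outcome of the round in expected time $|V|\,d^{O(1)}$.

We check that such an outcome preserves the invariants; primes denote new
values. The new rates are at most the rates $\tilde r$, so
$D'_x\le\tilde D_x$. This gives (I1), and the absence of (F1) gives (I2).

Let $u$ remain uncolored. The colors of $L(u)$ discarded in Step~4 contribute
nothing to $Z_u$, and those that stay live have $a'_x=\tilde a_x$. Since (F2) is
absent,
\begin{equation}\label{eq:supply}
\Phi'_u\ge Z_u\ge\Phi_u-h\,p(u)-h^2 .
\end{equation}
Since (F3) is absent, $s_u>h^2$. So $\Phi_u\ge\alpha/2$ by (I3), and
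$\Phi'_u\ge\alpha/4$.

If moreover $s'_u>h^2$, then $s'_u=s_u\mathrm e^{-\xi_u}$. Using
$1-\mathrm e^{-\xi}\ge\xi-\xi^2/2$ and $s_u\xi_u\le2h$, we get
\begin{equation}\label{eq:demand}
Q(s_u)-Q(s'_u)=s_u(1-\mathrm e^{-\xi_u})+h\xi_u\ge s_u\xi_u=(1-\alpha)\,h\,p(u).
\end{equation}
Together, \eqref{eq:supply} and \eqref{eq:demand} give (I3) for $j+1$.

Finally, $0<Q(s_u)\le2$ at all times. By \eqref{eq:basic} and \eqref{eq:demand},
$Q(s_u)$ falls by at least $\alpha h/(8\ell)$ in every round that leaves
$s_u>h^2$. So within $16\ell/(\alpha h)+1$ rounds, $u$ is colored or its clock
reaches $h^2$. In the latter case it is colored in the next round. Fewer than
$\ell^2/h$ rounds are needed.
\end{proof}

\subsubsection{The expected potential}

\begin{lemma}\label{lem:drift}
Assume (I1)--(I3). Let $u,w$ be uncolored vertices, and let $x\sim y$ be live
colors.
\begin{enumerate}
\item[(a)] The vertex $w$ stays uncolored with probability at most
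$\mathrm e^{-\xi_w}$. If $w=v(y)$, the same bound holds conditionally on neither
$x$ nor $y$ being hit.
\item[(b)] $\ex[\tilde r_y\mid x\text{ is not hit}]\le r_y$.
\item[(c)] $\ex Z_u\ge\Phi_u-h\,p(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The conditioning sets $X_z=0$ for $z\in N(x)\cup N(y)$ and leaves the other
variables independent. The only color of $L(w)$ in this set is $y$. Every other
live $z\in L(w)$ is therefore activated and not hit with probability at least
\[
(1-\mathrm e^{-hr_z})\,\mathrm e^{-h(\kappa_z+\beta_z)}\ge(1-\alpha/2)\,hr_z,
\]
by \eqref{eq:basic}. By \eqref{eq:disjoint} these events are independent. The
rates of these colors sum to at least
$(p(w)-\hat p)/s_w\ge(1-\alpha/2)\,p(w)/s_w$. So none of the events occurs with
probability at most
$\exp(-(1-\alpha/2)^2h\,p(w)/s_w)\le\mathrm e^{-\xi_w}$. The same argument
applies without conditioning.

(b) If $yz$ is a clean edge, then $z\notin N(x)$, since otherwise $xyz$ would be
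a triangle. Hence
$\Pr[y\text{ is not hit}\mid x\text{ is not hit}]\le\mathrm e^{-h\kappa_y}$.
With $w=v(y)$, part (a) gives
\[
\ex[\tilde r_y\mid x\text{ is not hit}]\le p_y\,\mathrm e^{-\xi_w}/s'_w\le p_y/s_w=r_y .
\]

(c) Let $x\in L(u)$ be live. By (b),
$\ex[\tilde D_x\mid x\text{ is not hit}]\le D_x$. The color $x$ is not hit with
probability $\mathrm e^{-h(\kappa_x+\beta_x)}$, and $\varphi$ is convex and
nonincreasing. By Jensen's inequality, the term of $x$ in $Z_u$ has expectation
at least $p_x\mathrm e^{-h\beta_x}\tilde a_x\varphi(D_x)$. Since
$0\le\tilde a_x\le\ell$,
\[
\mathrm e^{-h\beta_x}\tilde a_x\ge a_x-h\kappa_x-h\ell\beta_x\ge a_x-hD_x .
\]
Now use $D_x\varphi(D_x)\le1$ and sum over $x$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:flaws}}

\emph{Flaw (F1).} By \eqref{eq:disjoint}, the variables $\tilde p_x$ with
$x\in L(u)$ are independent. Each lies in $[0,2p_x]$ and has mean at most $p_x$,
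and $\sum_x(2p_x)^2\le8\hat p$. Hoeffding's inequality gives the bound
$\exp(-h^{-16}/4)$.

\medskip\noindent
\emph{Flaw (F3).} If $s_u=h^2$, then $\xi_u\ge\alpha/(8\ell h)$. Apply
Lemma~\ref{lem:drift}(a).

\medskip\noindent
\emph{Flaw (F2).} By Lemma~\ref{lem:drift}(c), it suffices to bound
$\Pr[Z_u<\ex Z_u-h^2]$. In this proof, sums over colors range over live colors.
Define
\[
c_y=\begin{cases}
h^{-3}p_y&\text{if }y\in L(u),\\
h^{-3}p_xp_y&\text{if $y$ has a (unique) neighbor }x\in L(u),\\
0&\text{otherwise.}
\end{cases}
\]
Put $C_w=\sum_{y\in L(w)}c_y$ for $w\ne u$, and $C_u=0$.

Regard $Z_u$ as a function of which colors are hit and which vertices are
colored. We always have $\tilde p_x\tilde a_x\le2\ell p_x$ and
$\tilde r_y\le2p_y/h^2$. Also $\tilde r_y$ has coefficient at most $\ell$ in
$\tilde D_x$, and $\varphi$ is $1$-Lipschitz and at most $1$. So changing whether
$y$ is hit changes $Z_u$ by at most $c_y$, and changing whether $w$ is colored
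changes it by at most $C_w$.

For live $z$ we have $1+\sum_{y\sim z}p_y\le\ell^2$, and $z$ has at most one
neighbor in $L(u)$. Therefore
\begin{equation}\label{eq:c}
\sum_yc_y\le2\ell^2h^{-3}\le h^{-4},\qquad
C_w\le2h^{17},\qquad
\sum_{y\sim z}c_y\le\ell^2h^{17}.
\end{equation}

Flipping $X_z$ can change whether $y$ is hit only if $y\sim z$. It can change
whether $w$ is colored only if $w=v(z)$, or $w=v(y)$ for an activated $y\sim z$.
So it changes $Z_u$ by at most
\[
\sum_{y\sim z}c_y+C_{v(z)}+\sum_{y\sim z}C_{v(y)}X_y .
\]
Reveal the variables $X_z$ of the live colors within distance two of $u$ in a
fixed order $\prec$, and consider the Doob martingale of $Z_u$. Its increment at
$z$ is $(X_z-\ex X_z)\,\delta_z$, where $\delta_z$ is determined by the earlier
variables and
\[
|\delta_z|\le\Gamma_z:=\sum_{y\sim z}c_y+C_{v(z)}
+\sum_{y\sim z}C_{v(y)}\bigl(X_y\mathbf 1[y\prec z]+hr_y\bigr).
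\]
The conditional variance of this increment is at most $hr_z\Gamma_z^2$.

Let $\mathcal E$ be the event that each revealed color has at most $h^{-2}$
activated neighbors, and that each vertex adjacent to $u$ has at most $h^{-2}$
activated colors. By \eqref{eq:basic}, these counts have means at most $1$ and
$2/h$ respectively. Chernoff's bound gives
$\Pr[\overline{\mathcal E}]\le d^{O(1)}2^{-1/h^2}$.

On $\mathcal E$, the estimates \eqref{eq:c} give $\Gamma_z\le h^{14}$ for all
$z$. Moreover $h\sum_{z\sim y}r_z\le1$ for live $y$, and
$h\sum_{z\in L(w)}r_z\le2/h$. So on $\mathcal E$,
\[
\sum_zhr_z\Gamma_z
\le\sum_yc_y+\frac2h\sum_wC_w+\sum_wC_w\sum_{y\in L(w)}(X_y+hr_y)
\le h^{-4}\Bigl(1+\frac4h+\frac1{h^2}\Bigr)\le2h^{-6}.
\]
Thus the conditional variances sum to at most $2h^8$ on $\mathcal E$.

Stop the martingale just before the first $z$ with $\Gamma_z>h^{14}$. This is
legitimate because $\Gamma_z$ is determined by the earlier variables, and it has
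no effect on $\mathcal E$. Freedman's inequality with $t=h^2$, $b=h^{14}$ and
$v=2h^8$ yields
\[
\Pr[Z_u<\ex Z_u-h^2]\le\exp(-h^{-4}/6)+\Pr[\overline{\mathcal E}]
\le\exp(-h^{-1/2}).\eqno\Box
\]

\subsection{Removing most triangles}\label{sec:reduce}

We pass to random sublists until the degree is slightly below $f$. Repeated
random reduction of the degree is a familiar device~\cite{AKS,LS}. Call $H$ a
\emph{$(q,d,t)$-cover} if its lists have size at least $q$, its degrees are at
most $d$, and its neighborhoods span at most $td^2$ edges.

\begin{lemma}\label{lem:sample}
Fix $\alpha\in(0,1/20]$ and let $b$ be large. Suppose that $b\le d\le2b^2$, that
$d/\ln^2b\le q\le d$, and that $t>0$. In any $(q,d,t)$-cover we can find, in
expected polynomial time, sublists that induce a $(q',d',t')$-cover, where
\[
q'=(1-b^{-\alpha})\,qb/d,\qquad d'=(1+b^{-\alpha})\,b,\qquad
t'=t+\sqrt t\;b^{\alpha-1/2}.
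\]
\end{lemma}

\begin{proof}
Trim the lists to size $\lceil q\rceil$, and keep each color independently with
probability $\theta=b/d$. Fix a color $x$. The number $N_x$ of its kept
neighbors has mean and variance at most $b$. The number $T_x$ of edges among
them has mean at most $tb^2$. Each edge shares an endpoint with at most $2d$
others, so the variance of $T_x$ is at most
$td^2(\theta^2+2d\theta^3)\le3tb^3$.

Call $x$ \emph{useful} if it is kept, $N_x\le d'$ and $T_x\le t'b^2$. By
Chebyshev's inequality, this has probability at least
\[
\theta\,(1-b^{2\alpha-1}-3b^{-2\alpha})\ge\theta\,(1-b^{-\alpha}/2).
\]
By \eqref{eq:disjoint}, these events are independent within a list. Since
$\theta q\ge b/\ln^2b$, Chernoff's bound shows that a given list has fewer than
$q'$ useful colors with probability at most $\exp(-\sqrt b)$. This event shares
variables with $b^{O(1)}$ others of its kind. Use the Moser--Tardos theorem to
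avoid them all, and retain the useful colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
We may assume $\epsilon\le1$. Put
\[
\alpha=\epsilon/20,\qquad b_0=f^{1/(1+5\alpha)},\qquad b_j=b_0^{2^j},
\]
and let $k$ be the largest index with $b_k\le d$. Starting from
$q=(1+\epsilon)d/\ln f$ and $t=1/f$, apply Lemma~\ref{lem:sample} with
$b=b_k,b_{k-1},\dots,b_0$ in turn. At each stage the current degree bound lies
in $[b,2b^2]$. The ratio $q/d$ is multiplied in total by
$\prod_j(1-b_j^{-\alpha})/(1+b_j^{-\alpha})=1-o(1)$ as $f\to\infty$. So the
hypotheses of the lemma hold throughout.

Each application increases $\sqrt t$ by at most $b^{\alpha-1/2}$. Since
$b_1^{1/2-\alpha}\ge f^{0.7}$, we have $\sqrt t\le2f^{-1/2}$ before the last
application. After it,
\[
t\le4/f+2f^{-1/2}\,b_0^{\alpha-1/2}\le6\,b_0^{-1-3\alpha/2},
\]
and the degree bound is $d_*=(1+b_0^{-\alpha})\,b_0$.

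If an edge $xy$ is not clean, then $y$ is an endpoint of an edge inside $N(x)$.
So each color meets at most $2td_*^2\le d_*^{1-\alpha}$ such edges. Finally,
$\ln f\le(1+5\alpha)\ln d_*$ and $(1+5\alpha)^2<1+\epsilon$, so the lists have
size at least
\[
(1-o(1))\frac{(1+\epsilon)\,d_*}{\ln f}\ge(1+5\alpha)\frac{d_*}{\ln d_*}.
\]
Trim the lists and apply Proposition~\ref{prop:core}.
\end{proof}

\section{Application to backtracking algorithms}\label{sec:back}

Consider $m$ independent variables and a family of constraints with distinct
scopes $c\subseteq[m]$, where $c$ is violated with probability $p_c$. The
backtracking algorithm of \cite[Section~5.1]{AIS} samples the first unassigned
variable. If this violates some constraint, it unassigns the scope of the first
violated one. Flaw $v$ means that variable $v$ is unassigned. By
\cite[Lemma~5.3]{AIS}, the algorithm obeys the standard table with $P=[m]$,
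$\gamma_v^\emptyset=1$, $\gamma_v^c=p_c$ for $c\ni v$, and all other charges
zero.

\emph{Shearer's condition} asks that $\sum_I\prod_{c\in I}(-p_c)>0$ for every
subfamily of the constraints, where $I$ ranges over the sets of pairwise
disjoint scopes in that subfamily. The next theorem replaces the sufficient
condition of \cite[Theorem~5.1]{AIS} by the exact one for this table. Its
counterpart for resampling is due to Kolipaka and Szegedy~\cite{KS}.

\begin{theorem}
For this table, $\Lambda<1$ if and only if Shearer's condition holds.
\end{theorem}

\begin{proof}
A \emph{trace} is a word in the scopes, up to exchanges of consecutive disjoint
scopes. Its weight is the product of the numbers $p_c$ over its letters. A scope
is \emph{initial} in a trace if some word representing the trace starts with it.
Distinct initial scopes are disjoint. It is known that Shearer's condition holds
exactly when the total weight $W$ of all traces is finite~\cite{CF,SS}.

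By Corollary~\ref{cor:matrix}, $\Lambda=\varrho(A)$. At a set $R$ with
$v=\min R$, a walk in $A$ has two kinds of step. It can move to $R-v$, with
weight $1$. Or it can \emph{fire} a scope $c$ with $c\cap R=\{v\}$ and move to
$R\cup c$, with weight $p_c$. The weight of a walk equals that of the trace it
fires.

Suppose that two walks from the same set fire the same trace, and that neither
extends the other. At their first difference one of them fires some $c\ni v$, so
$c$ is initial in the remaining trace. The other cannot fire a different scope
at this step, as that scope would also be initial and contain $v$. So it moves
to $R-v$, which is disjoint from $c$. It then cannot fire $c$ until it has fired
another scope meeting $c$. This contradicts $c$ being initial.

Hence walks with the same start and trace differ only in the number of final
steps of weight $1$, and there are at most $m+1$ of them. So every row of
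$\sum_tA^t$ has sum at most $(m+1)W$. Thus $W<\infty$ implies $\varrho(A)<1$.

Conversely, given a trace, start from $[m]$. Fire an initial scope of the
remaining trace whenever possible, and otherwise move to $R-v$. Every initial
scope always meets the current set, so this walk fires the whole trace before it
reaches $\emptyset$. Hence $W\le\sum_tA^t[[m],\emptyset]$, which is finite if
$\varrho(A)<1$.
\end{proof}

For example, take a single constraint on all $m$ variables, violated with
probability $p$. The threshold is $p<1$. Condition~\eqref{eq:AIS} requires
$1+p\psi^m<\psi$ for $\psi=\min_i\psi_i$, and hence $p<1/m$. So does
Kolmogorov's condition $(\star)$, which reduces to~\eqref{eq:AIS} when $P=[m]$.

\begin{thebibliography}{99}\small
\bibitem{AIK} D. Achlioptas, F. Iliopoulos, V. Kolmogorov. A local lemma for
focused stochastic algorithms. arXiv:1809.01537.
\bibitem{AIS} D. Achlioptas, F. Iliopoulos, A. Sinclair. Beyond the Lov\'asz
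Local Lemma: point to set correlations and their algorithmic applications.
FOCS 2019; arXiv:1805.02026.
\bibitem{AA} N. Alon, S. Assadi. Palette sparsification beyond $(\Delta+1)$
vertex coloring. APPROX/RANDOM 2020.
\bibitem{AKS} N. Alon, M. Krivelevich, B. Sudakov. Coloring graphs with sparse
neighborhoods. \emph{J. Combin. Theory Ser. B} 77 (1999).
\bibitem{ABD1} J. Anderson, A. Bernshteyn, A. Dhawan. Coloring graphs with
forbidden bipartite subgraphs. arXiv:2107.05595.
\bibitem{ABD2} J. Anderson, A. Bernshteyn, A. Dhawan. Coloring graphs with
forbidden almost bipartite subgraphs. arXiv:2203.07222.
\bibitem{ADK} J. Anderson, A. Dhawan, A. Kuchukova. Coloring locally sparse
graphs. arXiv:2402.19271.
\bibitem{CK} S. Cambie, R. J. Kang. Independent transversals in bipartite
correspondence-covers. \emph{Canad. Math. Bull.} 65 (2022).
\bibitem{CF} P. Cartier, D. Foata. \emph{Probl\`emes combinatoires de
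commutation et r\'earrangements}. Springer, 1969.
\bibitem{DKPS} E. Davies, R. J. Kang, F. Pirot, J.-S. Sereni. An algorithmic
framework for colouring locally sparse graphs. arXiv:2004.07151.
\bibitem{DTY} Z. Deng, Q. Tang, C. Yang. Colouring graphs with a forbidden
three-colourable subgraph. arXiv:2612.13245.
\bibitem{EL} P. Erd\H{o}s, L. Lov\'asz. Problems and results on 3-chromatic
hypergraphs and some related questions. In \emph{Infinite and Finite Sets}, 1975.
\bibitem{Fr} D. Freedman. On tail probabilities for martingales.
\emph{Ann. Probab.} 3 (1975).
\bibitem{HM} R. Howard, J. Matheson. Risk-sensitive Markov decision processes.
\emph{Management Sci.} 18 (1972).
\bibitem{HP} E. Hurley, F. Pirot. Colouring locally sparse graphs with the first
moment method. arXiv:2109.15215.
\bibitem{Jo} A. Johansson. Asymptotic choice number for triangle free graphs.
Manuscript, 1996.
\bibitem{KS} K. Kolipaka, M. Szegedy. Moser and Tardos meet Lov\'asz. STOC 2011.
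\bibitem{K1} V. Kolmogorov. Commutativity in the algorithmic Lov\'asz Local
Lemma. arXiv:1506.08547.
\bibitem{K2} V. Kolmogorov. Extensions of the algorithmic Lov\'asz Local Lemma.
arXiv:1910.01552.
\bibitem{LS} P.-S. Loh, B. Sudakov. Independent transversals in locally sparse
graphs. \emph{J. Combin. Theory Ser. B} 97 (2007).
\bibitem{MS} A. Martinsson, R. Steiner. Local Shearer bound. arXiv:2501.00567.
\bibitem{Mo} M. Molloy. The list chromatic number of graphs with small clique
number. \emph{J. Combin. Theory Ser. B} 134 (2019).
\bibitem{MR} M. Molloy, B. Reed. \emph{Graph Colouring and the Probabilistic
Method}, Chapter 13. Springer, 2002.
\bibitem{MT} R. Moser, G. Tardos. A constructive proof of the general Lov\'asz
Local Lemma. \emph{J. ACM} 57 (2010).
\bibitem{OAI} OpenAI. Correspondence coloring graphs with a forbidden clique.
Preprint, 2026.
\bibitem{SS} A. Scott, A. Sokal. The repulsive lattice gas, the independent-set
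polynomial, and the Lov\'asz Local Lemma. \emph{J. Stat. Phys.} 118 (2005).
\bibitem{Sh83} J. Shearer. A note on the independence number of triangle-free
graphs. \emph{Discrete Math.} 46 (1983).
\bibitem{Sh85} J. Shearer. On a problem of Spencer. \emph{Combinatorica} 5 (1985).
\end{thebibliography}

\end{document}
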